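\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{float}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\setm}{\setminus}
\newcommand{\omg}{{\omega_1}}
\newcommand{\oo}{{\omega}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\mc}[1]{{\mathcal{#1}}}
\DeclareMathOperator{\cf}{cf}


\begin{document}
\title[A large first countable, Lindel\"of $T_1$ space]{A first countable, Lindel\"of $T_1$ space that is larger than the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Arhangel'ski\u\i's theorem, a first countable, Lindel\"of Hausdorff space has at most $\cont$ points, and it is an old question whether $T_1$ can replace Hausdorff. We prove in ZFC that it cannot: there is a first countable, Lindel\"of $T_1$ space of size $2^\cont$, and there are such spaces of arbitrarily large size below the first inaccessible cardinal. These spaces are productively Lindel\"of and have Lindel\"of countable powers. We also show that under $V=L$ there is a counterexample with the Rothberger property.
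\end{abstract}

\maketitle

\section{Introduction}

A space is \emph{Lindel\"of} if each of its open covers has a countable subcover; no separation axiom is included in this term. In 1969, Arhangel'ski\u\i\ \cite{Ar} proved that $|X|\le 2^{L(X)\chi(X)}$ for every Hausdorff space $X$, where $L(X)$ is the Lindel\"of degree and $\chi(X)$ is the character. In particular, a first countable, Lindel\"of Hausdorff space has size at most $\cont=2^{\aleph_0}$. A long-standing question, usually attributed to Arhangel'ski\u\i, asks whether the same is true for $T_1$ spaces. Background on this question can be found in \cite{H,Bo,Got}.

There has been progress in both directions. Gryzlov \cite{Gr} proved that a compact $T_1$ space with points $G_\delta$ has size at most $\cont$. Bonanzinga \cite{Bo} and Gotchev \cite{Got} extended Arhangel'ski\u\i's inequality to $T_1$ spaces that satisfy weak forms of the Hausdorff axiom. On the other side, Juh\'asz \cite{J} constructed Lindel\"of $T_1$ spaces with points $G_\delta$ of arbitrarily large size below the first measurable cardinal. Regular Lindel\"of spaces with points $G_\delta$ and more than $\cont$ points exist consistently, by work of Shelah, Gorelic, Dow and Usuba \cite{Sh,Gor,Do,Us}. None of these examples is first countable. As far as we know, no first countable counterexample was available even under additional axioms.

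\medskip

In Section \ref{sec:1}, we give such a counterexample in ZFC, of size $2^\cont$ (Theorem \ref{thm:constr}). The main device resembles one in Soukup and Szeptycki's construction of a Lindel\"of space that is not strongly $D$ \cite{SSz2}, and comes from its predecessor \cite{SSz}.\footnote{The $D$-space problem, which motivated those papers, has since been answered under CH by Tsaban \cite{Ts}.} They work with a coarse topology in which a large family of finite sets forms a local $\pi$-network at a suitable point. That is, each neighbourhood of the point contains a \emph{whole} member of the family, and this produces the $\oo$-covers behind the Lindel\"of property. In our space, every point carries a finite set which determines its countably many basic neighbourhoods. To lie in a neighbourhood of another point, it must bring this whole finite set along. The requirement keeps the basic neighbourhoods open, and the $\pi$-network property shows that it is met often enough for the space to be Lindel\"of. As we do not aim for a hereditarily Lindel\"of space, compactness can do the work that $\diamondsuit$ does in \cite{SSz2}.

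Three further ideas are borrowed. Like Juh\'asz's example \cite{J}, our space has $\oo$ layers, each of which supplies limits for the ultrafilters on the previous one. Labelling the levels of a tree by reals, in order to make its branches $G_\delta$ points, is suggested by the constructions of Dow and Usuba \cite{Do,Us}. The passage to larger cardinals follows the Ulam--Tarski proof that measurable cardinals are inaccessible \cite{U}.

In Section \ref{sec:2}, we iterate the construction and obtain examples of every size $\beth_\alpha$ below the first inaccessible cardinal (Theorem \ref{thm:large}). Hence it is consistent that there is no bound at all on the size of first countable, Lindel\"of $T_1$ spaces. We then show that the corresponding question for Rothberger spaces is independent of ZFC, relative to a measurable cardinal (Theorem \ref{thm:roth} and the remark after it). Figure \ref{fig:table} collects the answers, and the final section lists some questions that we could not settle.

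\begin{figure}[H]
\centering
{\small
\begin{tabular}{l|c|c|c}
 & first countable, $T_2$ & first countable, $T_1$ & points $G_\delta$, $T_1$\\
\hline
compact & yes & yes & yes\\
Rothberger & yes & \textbf{independent} (Theorem \ref{thm:roth}) & independent\\
Lindel\"of & yes & \textbf{no} (Theorem \ref{thm:constr}) & no
\end{tabular}}
\caption{Is the size of the space at most $\cont$?}
\label{fig:table}
\end{figure}

\subsection{Notation and terminology}
We write $[Z]^{<\oo}$ for the set of finite subsets of $Z$, including $\emptyset$, and $[Z]^{\le n}$ for those of size at most $n$. Inaccessible means strongly inaccessible. An \emph{$\oo$-cover} of a space is a family of open sets such that each finite subset of the space is contained in one of them.

If $\mc D$ is an ultrafilter on a set $A$, a statement holds \emph{for most} $q\in A$ when the set of those $q$ for which it holds belongs to $\mc D$. If $A$ is a subset of a space, then $\mc D$ \emph{converges} to a point $p$ when $V\cap A\in\mc D$ for every neighbourhood $V$ of $p$. Limits need not be unique.

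We call a space $X$ \emph{layered} if it is first countable and $T_1$, and it comes with sets $X_0\subseteq X_1\subseteq\dots$ whose union is $X$, such that every ultrafilter on $X_n$ converges to some point of $X_{n+1}$. For example, a first countable, compact Hausdorff space is layered, with $X_n=X$ for all $n$.

\section{The construction}\label{sec:1}

This section is devoted to the following result.

\begin{theorem}\label{thm:constr}
There is a first countable, Lindel\"of $T_1$ space of size $2^\cont$.
\end{theorem}

Since the construction will be used again in Section \ref{sec:2}, we describe it in general form. Its ingredients are
\begin{itemize}
\item a first countable $T_1$ space $Z$,
\item a subset $L\subseteq Z$ with a well-order $\prec$, and
\item a set $Y$ of functions with domain $L$.
\end{itemize}
For Theorem \ref{thm:constr}, both $Z$ and $L$ will be the Cantor set and $Y$ will be $2^L$.

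For distinct $f,g\in Y$, let $\Delta(f,g)$ be the $\prec$-least $r\in L$ with $f(r)\neq g(r)$. Suppose that $f\ne g$, $g\ne h$ and $\Delta(f,g)\neq\Delta(g,h)$. All three functions agree below the smaller of these two values, and at that value exactly one of $f,h$ agrees with $g$. Therefore
\begin{equation}\label{eq:delta}
f\neq h\quad\text{and}\quad \Delta(f,h)\in\{\Delta(f,g),\Delta(g,h)\}.
\end{equation}

The underlying set of our space is
$$X=X(Z,Y)=Y\times[Z]^{<\oo}.$$
Let $p=(f,F)\in X$ and let $U$ be an open subset of $Z$ with $F\subseteq U$. The set $B(p,U)$ consists of $p$ itself, together with all $(g,G)\in X$ such that $G\subseteq U$ and one of the following holds:
\begin{enumerate}[(a)]
\item $g\neq f$ and $\Delta(f,g)\in U\setm F$;
\item $g=f$ and $G\not\subseteq F$.
\end{enumerate}
Whenever we write $B(p,U)$, it is understood that $U$ is open and contains the second coordinate of $p$. Note that
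\begin{equation}\label{eq:mono}
U'\subseteq U\quad\text{implies}\quad B(p,U')\subseteq B(p,U).
\end{equation}

The requirement $G\subseteq U$ is what makes these sets open.

\begin{claim}\label{clm:open}
If $q\in B(p,U)$, then $B(q,U')\subseteq B(p,U)$ for some $U'$.
\end{claim}

\begin{proof}
Let $p=(f,F)$ and $q=(g,G)$. We may assume that $q\neq p$, so $G\subseteq U$. Put $E=F$ if $g=f$, and $E=F\cup\{\Delta(f,g)\}$ if $g\neq f$. Since $Z$ is $T_1$ and $E$ is finite, the set
$$U'=U\setm(E\setm G)$$
is open. Moreover,
$$G\subseteq U'\subseteq U\quad\text{and}\quad U'\setm G\subseteq U\setm E\subseteq U\setm F.$$
Take any $(h,H)\in B(q,U')$ other than $q$. Then $H\subseteq U'\subseteq U$, so it remains to verify (a) or (b) for $(h,H)$ with respect to $p$ and $U$. There are four cases.

If $g=f$ and $h=g$, then $H\not\subseteq G$. So $H$ meets $U'\setm G$, which is disjoint from $F$, and (b) holds.

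If $g=f$ and $h\neq g$, then $\Delta(f,h)=\Delta(g,h)\in U'\setm G\subseteq U\setm F$, and (a) holds.

If $g\neq f$ and $h=g$, then $\Delta(f,h)=\Delta(f,g)\in U\setm F$, and (a) holds.

Finally, suppose that $g\neq f$ and $h\neq g$. Then $\Delta(f,g)\in U\setm F$ and $\Delta(g,h)\in U'\setm G\subseteq U\setm E$. As $\Delta(f,g)\in E$, these two values are different, and both of them lie in $U\setm F$. Now \eqref{eq:delta} gives (a).
\end{proof}

By Claim \ref{clm:open} and \eqref{eq:mono}, the sets $B(p,U)$ form a base for a topology on $X$, and for fixed $p$ they form a local base at $p$. From now on, $X$ carries this topology.

\begin{prop}\label{prop:t1}
The space $X(Z,Y)$ is first countable and $T_1$.
\end{prop}

\begin{proof}
Let $p=(f,F)$. Since $F$ is finite and $Z$ is first countable, there are open sets $U_n\supseteq F$ for $n<\oo$ such that every open set containing $F$ contains some $U_n$. By \eqref{eq:mono}, the sets $B(p,U_n)$ form a local base at $p$.

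Now let $q=(g,G)\neq p$. If $g\neq f$, put $U=Z\setm(\{\Delta(f,g)\}\setm F)$. Then $\Delta(f,g)\notin U\setm F$, so $q\notin B(p,U)$. If $g=f$, put $U=Z\setm(G\setm F)$. Then $G\subseteq U$ and $G\not\subseteq F$ cannot both hold, so again $q\notin B(p,U)$.
\end{proof}

We turn to the covering properties. In the next proof, the finite sets carried by the points of a given layer are shown to form a local $\pi$-network at a single finite set. Adding at most one point to that set takes care of the first coordinates.

\begin{prop}\label{prop:power}
Suppose that $Z$ is layered and $L\subseteq Z_0$. Then $X=X(Z,2^L)$ is layered by the sets
$$X_n=2^L\times[Z_n]^{\le n}.$$
\end{prop}

\begin{proof}
The sets $X_n$ increase and cover $X$. Let $\mc D$ be an ultrafilter on $X_n$; we look for a limit in $X_{n+1}$. A principal ultrafilter converges to the point that generates it, so assume that $\mc D$ is non-principal. Write $q=(g_q,G_q)$ for $q\in X_n$.

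There is $k\le n$ such that $|G_q|=k$ for most $q$. For these $q$, fix an enumeration $G_q=\{z^i_q:i<k\}$. For each $i<k$, the image of $\mc D$ under $q\mapsto z^i_q$ is an ultrafilter on $Z_n$, so it converges to some $z^i\in Z_{n+1}$. The set $F_0=\{z^i:i<k\}$ has the following property:
\begin{equation}\label{eq:pi}
\text{if $U\supseteq F_0$ is open, then $G_q\subseteq U$ for most $q$.}
\end{equation}
Next, define $f\in 2^L$ by letting $f(r)$ be the value that $g_q(r)$ takes for most $q$.

Suppose first that $g_q=f$ for most $q$, and let $p=(f,F_0)\in X_{n+1}$. Only finitely many $q$ satisfy both $g_q=f$ and $G_q\subseteq F_0$. As $\mc D$ is non-principal, most $q$ satisfy (b) with respect to $p$. Together with \eqref{eq:pi}, this shows that each $B(p,U)$ contains most $q$.

Now suppose that $g_q\neq f$ for most $q$, and let $\mc E$ be the image of $\mc D$ under $q\mapsto\Delta(f,g_q)$. This is an ultrafilter on $L$. It is non-principal: if $\Delta(f,g_q)=r$ for most $q$, then $g_q(r)\neq f(r)$ for most $q$, contrary to the definition of $f$. Since $L\subseteq Z_0$, the ultrafilter $\mc E$ converges to some $z\in Z_1\subseteq Z_{n+1}$. Let
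$$F=F_0\cup\{z\}\quad\text{and}\quad p=(f,F)\in X_{n+1}.$$
If $U\supseteq F$ is open, then $U\cap L\in\mc E$, while the finite set $F\cap L$ is not in $\mc E$. Hence $\Delta(f,g_q)\in U\setm F$ for most $q$. By \eqref{eq:pi} and (a), the set $B(p,U)$ contains most $q$.

In both cases, $\mc D$ converges to $p$.
\end{proof}

\begin{prop}\label{prop:lind}
If $X$ is layered, then for each $n<\oo$, every open cover of $X$ has a finite subfamily that covers $X_n$. In particular, $X$ is Lindel\"of.
\end{prop}

\begin{proof}
If no finite subfamily of the open cover $\mc W$ covers $X_n$, then the sets $X_n\setm W$ for $W\in\mc W$ belong to a common ultrafilter on $X_n$. This ultrafilter converges to no point of $\bigcup\mc W=X$, a contradiction.
\end{proof}

Finally, let $Z$ be the Cantor set with $Z_n=Z$ for all $n$, and let $L=Z$ carry a well-order of type $\cont$. The space $X(Z,2^L)$ has size $2^\cont$. It is first countable and $T_1$ by Proposition \ref{prop:t1}, and Lindel\"of by Propositions \ref{prop:power} and \ref{prop:lind}. Theorem \ref{thm:constr} is proved.

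\medskip

It is easy to see where the usual closing-off argument fails for this space. Take distinct points $r_n\in Z$ converging to $z$, and $s\in L$ with $r_n\prec s$ for all $n$. Fix $f\in 2^L$ and let $g_n$ differ from $f$ exactly at $r_n$. Then the sequence $(g_n,\emptyset)$ converges to $(h,\{z\})$ for each of the $2^\cont$ functions $h$ that agree with $f$ below $s$.

\section{Larger spaces and stronger covering properties}\label{sec:2}

The output of Proposition \ref{prop:power} is again layered, so the construction can be repeated.

\begin{theorem}\label{thm:large}
Suppose that no cardinal $\le\beth_\alpha$ is inaccessible. Then there is a layered space of size $\beth_\alpha$. In particular, there is a first countable, Lindel\"of $T_1$ space of size $\beth_\alpha$.
\end{theorem}

For the limit stages, we need a way of summing layered spaces.

\begin{claim}\label{clm:sum}
Let $Z$ be layered and $I\subseteq Z_0$. Let $Z^i$ for $i\in I$ be layered spaces, disjoint from $Z$ and from each other. Then $S=Z\cup\bigcup_{i\in I}Z^i$ has a topology in which it is layered by the sets $S_n=Z_n\cup\bigcup_{i\in I}Z^i_n$.
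\end{claim}

\begin{proof}
A point of $Z^i$ keeps its open neighbourhoods from $Z^i$. The basic neighbourhoods of $z\in Z$ are the sets
$$C(z,U)=U\cup\bigcup\{Z^i:i\in (I\cap U)\setm\{z\}\},$$
where $U$ is an open neighbourhood of $z$ in $Z$. These sets increase with $U$, and $C(w,U\setm\{z\})\subseteq C(z,U)$ for every $w\in U\setm\{z\}$. So we have defined a first countable topology.

To check the $T_1$ axiom, note that each $Z^i$ is an open $T_1$ subspace. If $z\in Z$ and $w\in Z\setm\{z\}$, then $C(z,Z\setm\{w\})$ omits $w$. If $z\in Z$ and $i\in I$, then $C(z,Z\setm(\{i\}\setm\{z\}))$ is disjoint from $Z^i$.

Let $\mc D$ be an ultrafilter on $S_n$. If $\mc D$ contains $Z_n$ or one of the sets $Z^i_n$, then it has a limit in $Z_{n+1}$ or in $Z^i_{n+1}$, and this is also a limit in $S$. Otherwise, the map that sends each point of $Z^i$ to $i$ takes $\mc D$ to a non-principal ultrafilter on $I$. The latter converges to some $z\in Z_1$. For every open $U\ni z$, most points of $S_n$ then lie in some $Z^i$ with $i\in U\setm\{z\}$. Thus $\mc D$ converges to $z\in S_{n+1}$.
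\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
By induction on $\alpha$, we find a layered space $X$ with $|X|=|X_0|=\beth_\alpha$. For $\alpha=0$, take the convergent sequence $\oo+1$.

If $Z$ works for $\alpha$, well-order $L=Z_0$ and let $X=X(Z,2^L)$. This space is layered by Proposition \ref{prop:power}, and both $X$ and $X_0=2^L\times\{\emptyset\}$ have size $\beth_{\alpha+1}$.

Let $\alpha$ be a limit ordinal. Then $\beth_\alpha$ is an uncountable strong limit cardinal that is not inaccessible, so $\cf(\alpha)=\cf(\beth_\alpha)<\beth_\alpha$. Pick $\beta<\alpha$ with $\cf(\alpha)\le\beth_\beta$, a space $Z$ that works for $\beta$, and $I\subseteq Z_0$ of size $\cf(\alpha)$. Choose ordinals $\alpha_i<\alpha$ for $i\in I$ that are cofinal in $\alpha$, and let $Z^i$ work for $\alpha_i$. The space $S$ from Claim \ref{clm:sum} satisfies $|S|=|S_0|=\beth_\alpha$.

The last sentence of the theorem follows from Proposition \ref{prop:lind}.
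\end{proof}

These examples can also be made separable. Add a countably infinite set $N$ of isolated points to $X$, and let the basic neighbourhoods of an old point be its old open neighbourhoods together with a cofinite subset of $N$. Then $N$ is dense, and the new space is layered by the sets $X_n\cup N$.

\medskip

By Gryzlov's theorem, a $\sigma$-compact, first countable $T_1$ space has size at most $\cont$. Layered spaces nevertheless share the familiar product properties of $\sigma$-compact spaces, with the usual proofs.

\begin{prop}\label{prop:prod}
If $X$ is layered, then $X^\oo$ is Lindel\"of, and $X\times T$ is Lindel\"of for every Lindel\"of space $T$.
\end{prop}

\begin{proof}
Let $\mc W$ be a cover of $X^\oo$ by basic open sets, and let $s\in\oo^\oo$. Every ultrafilter on $\prod_{i<\oo}X_{s(i)}$ converges in $X^\oo$, since it does so in each coordinate. As in Proposition \ref{prop:lind}, finitely many members of $\mc W$ cover this product. They restrict only the first $m$ coordinates for some $m$, so they cover
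$$K_{s\restriction m}=\prod_{i<m}X_{s(i)}\times X^{\oo\setm m}.$$
There are only countably many sets of the form $K_{s\restriction m}$, and those that we have obtained cover $X^\oo$. Hence $\mc W$ has a countable subcover.

Now let $\mc W$ be a cover of $X\times T$ by open rectangles. Given $n<\oo$ and $t\in T$, Proposition \ref{prop:lind} yields finitely many members of $\mc W$ that meet $X\times\{t\}$ and cover $X_n\times\{t\}$. They cover $X_n\times V$ for some neighbourhood $V$ of $t$. For each $n$, countably many such sets $V$ cover $T$, and we are done.
\end{proof}

Our last theorem concerns a covering property for which no ZFC example can be expected. A space is \emph{Rothberger} if for every sequence $(\mc W_n)_{n<\oo}$ of open covers, there are $W_n\in\mc W_n$ such that $\{W_n:n<\oo\}$ is a cover.

\begin{theorem}\label{thm:roth}
If $V=L$, then there is a first countable, Rothberger $T_1$ space of size $\aleph_2>\cont$.
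\end{theorem}

Scheepers \cite{Sch} proved, relative to a measurable cardinal, that it is consistent that every Rothberger space with points $G_\delta$ has size at most $\cont$; see also \cite{Ta,ST}. So the conclusion that a first countable, Rothberger $T_1$ space can be larger than $\cont$ is independent of ZFC, relative to a measurable cardinal.

Besides GCH, we use two known consequences of $V=L$.
\begin{enumerate}[(I)]
\item There is a set of reals $Z$ of size $\aleph_1$ such that for every sequence $(\mc U_n)_{n<\oo}$ of $\oo$-covers of $Z$, there are $U_n\in\mc U_n$ for which $\{U_n:n<\oo\}$ is an $\oo$-cover. Every $\gamma$-set has this property \cite{GN}, and uncountable $\gamma$-sets exist under CH \cite{GM}.
\item There is a Kurepa tree with no Aronszajn subtree; see \cite{De,JW}. That is, there is a tree $T$ of height $\omg$ with countable levels and $\aleph_2$ cofinal branches, in which every uncountable, downward closed subset contains a cofinal branch.
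\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:roth}]
Take $Z$ and $T$ as above. Well-order $Z$ in type $\omg$ and identify it with $\omg$ by means of this order. Let $Y$ be the set of cofinal branches of $T$, each viewed as the function that assigns to $\alpha<\omg$ its node on level $\alpha$. The space $X=X(Z,Y)$ has size $\aleph_2$, and it is first countable and $T_1$ by Proposition \ref{prop:t1}.

Suppose that a sequence of open covers of $X$ is given. Re-index it as the covers $\mc W_{k,n}$ for $k,n<\oo$ together with the covers $\mc V_m$ for $m<\oo$.

Fix $f\in Y$ and $k<\oo$. For each $n$, consider the open sets $U\subseteq Z$ for which there is a finite $F\subseteq U$ such that $B((f,F),U)$ is contained in a member of $\mc W_{k,n}$. These sets form an $\oo$-cover of $Z$. By (I), we can choose finite sets $F^f_{k,n}$ and open sets $U^f_{k,n}\supseteq F^f_{k,n}$ for $n<\oo$ so that
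\begin{enumerate}[(i)]
\item $B^f_{k,n}=B((f,F^f_{k,n}),U^f_{k,n})$ is contained in a member of $\mc W_{k,n}$, and
\item $\{U^f_{k,n}:n<\oo\}$ is an $\oo$-cover of $Z$.
\end{enumerate}
The set $E_f=\bigcup_{k,n<\oo}F^f_{k,n}$ is countable, so there is $\alpha_f<\omg$ above all of its elements.

\begin{claim}\label{clm:cone}
Let $f\in Y$ and $k<\oo$. If $(g,G)\in X$ and $g(\alpha_f)=f(\alpha_f)$, then either $(g,G)\in\bigcup_{n<\oo}B^f_{k,n}$, or $g=f$ and $G\subseteq E_f$.
\end{claim}

\begin{proof}
If $g\neq f$, then $\Delta(f,g)$ is above $\alpha_f$ and hence outside $E_f$. By (ii), there is $n$ with $G\cup\{\Delta(f,g)\}\subseteq U^f_{k,n}$, and then $(g,G)\in B^f_{k,n}$ by (a). If $g=f$ and $G\not\subseteq E_f$, choose $n$ with $G\subseteq U^f_{k,n}$ and use (b).
\end{proof}

The next claim is the argument of Juh\'asz and Weiss \cite{JW}.

\begin{claim}\label{clm:tree}
There are $f_k\in Y$ for $k<\oo$ such that every $g\in Y$ satisfies $g(\alpha_{f_k})=f_k(\alpha_{f_k})$ for some $k$.
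\end{claim}

\begin{proof}
Let $A=\{f(\alpha_f):f\in Y\}$, and let $T'$ be the set of nodes of $T$ that have no element of $A$ at or below them. The set $T'$ is downward closed and contains no cofinal branch. By (II) it is countable, so it misses some level $\beta$. Thus every $g\in Y$ passes through an element of $A$ of height at most $\beta$. There are only countably many such elements, and we pick for each of them an $f$ which witnesses that it belongs to $A$.
\end{proof}

For $k,n<\oo$, select a member of $\mc W_{k,n}$ that contains $B^{f_k}_{k,n}$. By Claims \ref{clm:cone} and \ref{clm:tree}, the selected sets cover all points of $X$ outside the countable set
$$\bigcup_{k<\oo}\big(\{f_k\}\times[E_{f_k}]^{<\oo}\big).$$
We cover the remaining points one at a time, using one member of each $\mc V_m$. Hence $X$ is Rothberger.
\end{proof}

\section{Open problems}

A Lindel\"of space with points $G_\delta$ carries no countably complete, non-principal ultrafilter, because each point would have a neighbourhood outside such an ultrafilter. So its size is less than the first measurable cardinal. Theorem \ref{thm:large} stops short of this bound, and we do not know what happens in between.

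\begin{prob}
Are there first countable, Lindel\"of $T_1$ spaces of arbitrarily large size below the first measurable cardinal? Does ZFC prove that there is one whose size is at least the first inaccessible cardinal, if such a cardinal exists?
\end{prob}

Under GCH, Theorem \ref{thm:large} realizes every infinite cardinal below the first inaccessible. Without GCH, the smallest case is already unclear.

\begin{prob}
Is there, in ZFC, a first countable, Lindel\"of $T_1$ space of size exactly $\cont^+$?
\end{prob}

A first countable space in which sequences have unique limits is Hausdorff, so there is little room for stronger separation axioms. Other natural strengthenings remain.

\begin{prob}
Is there a first countable, Lindel\"of $T_1$ space of size greater than $\cont$ which is
\begin{enumerate}[(a)]
\item sober, or
\item quasi-metrizable?
\end{enumerate}
\end{prob}

Many more questions on Arhangel'ski\u\i's inequality and its variants are discussed in \cite{H,Ta}.

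\end{document}
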